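\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{On the integrability of $m$-subharmonic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove B\l ocki's conjecture that every $m$-subharmonic function in $\C^n$ is locally in $L^q$ for all $q<nm/(n-m)$, together with the weak type estimate at the critical exponent.
\end{abstract}

\section{Introduction}

Let $\Omega$ be a domain in $\C^n$ and let $1\le m\le n-1$. This paper concerns the \emph{$m$-subharmonic functions} in $\Omega$, that is, the weak solutions of
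\begin{equation}\label{eq.msh}
\sigma_k(Hu)\ge0,\qquad k=1,\dots,m,
\end{equation}
where $Hu=(u_{j\bar l})$ is the complex Hessian and $\sigma_k$ is the $k$-th elementary symmetric function of its eigenvalues.

These are the admissible functions of the complex Hessian equation $\sigma_m(Hu)=f$, whose potential theory was founded by B\l ocki \cite{Blo05a}. They lie between the subharmonic functions ($m=1$) and the plurisubharmonic functions ($m=n$). Set
\begin{equation}\label{eq.gp}
\gamma:=\frac{2(n-m)}{m},\qquad p:=\frac{2n}{\gamma}=\frac{nm}{n-m}.
\end{equation}
The fundamental solution $-|z|^{-\gamma}$ belongs to $L^q_{\rm loc}$ exactly when $q<p$. B\l ocki conjectured in \cite{Blo05a} that \emph{every} $m$-subharmonic function belongs to $L^q_{\rm loc}$ for all $q<p$. Dinew and Ko\l odziej \cite{DK14} confirmed this for functions that are bounded near the boundary. The difficulty in general is that the singular set may reach the boundary, and then the $L^1$ norm of $u$ does not control the mass of $\sigma_m(Hu)$.

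Our proof uses a formula from Z.~Li's work \cite{Li17} on the exterior Dirichlet problem for special Lagrangian equations, which builds on \cite{BLL14}. Under a rank one perturbation of a matrix each $\sigma_k$ changes linearly, with a coefficient depending on the direction of the perturbation. In \cite{Li17}, estimating the directional terms uniformly over all directions reduces a Hessian inequality to an ordinary differential one, and produces barriers. Two steps of our proof resemble this. First, we bound the Levi form of $u$ from below in every direction, up to terms that can be integrated by parts. The resulting ordinary differential inequality shows that the Hessian mass of the mollifications of $u$ grows at most like a power of a logarithm. Second, we use two radial barriers outside a cluster of singularities to remove the logarithm.

Our results are the following.

\begin{theorem}\label{thm.main}
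Let $1\le m\le n-1$ and $\Omega'\Subset\Omega\subset\C^n$. There is a constant $C=C(n,m,\Omega',\Omega)$ such that every $m$-subharmonic function $u\in L^1(\Omega)$ satisfies
\[
\big|\{z\in\Omega':|u(z)|>t\}\big|\le C\left(\frac{\|u\|_{L^1(\Omega)}}{t}\right)^{\frac{nm}{n-m}},\qquad\forall t>0.
\]
In particular, every $m$-subharmonic function is in $L^q_{\rm loc}$ for all $q<nm/(n-m)$.
\end{theorem}

\begin{theorem}\label{thm.grad}
Let $2\le m\le n-1$. Then every $m$-subharmonic function is in $W^{1,q}_{\rm loc}$ for all $q<2$.
\end{theorem}

\begin{theorem}\label{thm.herm}
Let $(X,\omega)$ be a compact connected Hermitian manifold of dimension $n$, let $\chi$ be a continuous real $(1,1)$-form, and let $2\le m\le n-1$ and $1\le q<nm/(n-m)$. There is a constant $C$ such that
\[
\|\varphi-\sup\nolimits_X\varphi\|_{L^q(X)}\le C
\]
for all $\varphi\in C^2(X)$ with $(\chi+i\partial\bar\partial\varphi)^k\wedge\omega^{n-k}\ge0$, $k=1,\dots,m$.
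\end{theorem}

\begin{remark}
\begin{enumerate}[(1)]
\item The exponents in Theorems \ref{thm.main} and \ref{thm.grad} are optimal, since $-|z|^{-\gamma}\notin L^p_{\rm loc}$ and $\log|z_1|\notin W^{1,2}_{\rm loc}$. For $m=1$, Theorem \ref{thm.main} is the classical estimate for Newtonian potentials. We therefore assume $2\le m\le n-1$ from now on.

\item For arbitrary $m$-subharmonic functions, the earlier results known to us give $q<m$ \cite{Blo05a} and $q<n/(n-m)$. The latter follows from the volume--capacity inequality of \cite{DK14}, and was proved on Hermitian manifolds by Fang \cite{Fang}. The full range $q<p$ was obtained under conditions at the boundary, in \cite{DK14} and, for Cegrell's energy classes, in \cite{AC20}.

\item The analogue of the conjecture for real $k$-convex functions is a theorem of Trudinger and Wang \cite{TW99}. It follows from the fact that such functions are subsolutions of a $q$-Laplace equation with $q>2$. This has no complex counterpart, because any pluriharmonic function may be added to $u$.
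\end{enumerate}
\end{remark}

Section \ref{sec.prel} fixes the notation and collects standard facts. In Section \ref{sec.QP} we study a density $\theta$ and two polynomials $L_k,L_k^e$, and obtain from them a lower and an upper bound for the Hessian mass. In Section \ref{sec.proof} we construct the barriers, reduce the three theorems to a packing estimate for $\theta$ (Lemma \ref{lem.pack}), and prove that estimate. The algebraic inequality behind the upper bound (Lemma \ref{lem.key}) is proved in the appendix.

\section{Preliminary}\label{sec.prel}

\subsection{Notation}

A Hermitian matrix $A$ is identified with the form $A(e)=\sum A_{jl}e_j\bar e_l$, and $|A|$ is its Hilbert--Schmidt norm. For a unit vector $e$ we put $P_e:=(\bar e_je_l)$ and denote by $A^e$ the restriction of the form $A$ to $e^\perp$. For $a\in\R^n$, $\sigma_{k;i}(a)$ is $\sigma_k$ of $a$ with $a_i$ deleted, and $a_J:=\prod_{i\in J}a_i$. The gradient of $\sigma_k$ at $A$ is denoted by $T_{k-1}(A)$, so that $T_{k-1}(\diag a)=\diag(\sigma_{k-1;i}(a))$. We write
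\[
\Gamma_k:=\{\sigma_1\ge0,\dots,\sigma_k\ge0\}
\]
for the \emph{closed} G\aa rding cone, both of vectors and of Hermitian matrices.

Fix a smooth radial function $\psi$ of integral one, positive in $B_{1/2}$ and zero elsewhere. Put $\psi_r(z):=r^{-2n}\psi(z/r)$ and
\[
u_r:=u*\psi_r*\psi_r .
\]
A subharmonic function $u\not\equiv-\infty$ is \emph{$m$-subharmonic} if its mollifications have complex Hessian in $\Gamma_m$. This agrees with the definition in \cite{Blo05a}. The mean of $u$ over $\partial B_r(x)$ is $M_ru(x)$, with $M_0u=u$, and $\Delta u$ is regarded as a measure.

A \emph{dyadic number} is an integer power of $2$. A set is \emph{$r$-separated} if distinct points of it are at distance at least $r$. The constants $c,C>0$ may change from line to line. They never depend on the functions considered, on the small radii, or on the number $N$ of points below.

\subsection{Some preliminary lemmas}

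We start with the rank one formula of \cite{BLL14} and \cite[Lemma 2.1]{Li17}, in Hermitian form.

\begin{lemma}\label{lem.r1}
If $A=\diag a$, $|e|=1$, $t\in\R$ and $1\le k\le n$, then
\[
\sigma_k(A+tP_e)-\sigma_k(A)=t\sum_{i=1}^n\sigma_{k-1;i}(a)|e_i|^2=t\,\sigma_{k-1}(A^e).
\]
\end{lemma}

\begin{proof}
Expand the principal minors, once in the given basis and once in a unitary basis containing $e$.
\end{proof}

A radial function $g(\tau)$, $\tau=|z|^2$, has complex Hessian $g'I+\tau g''P_{z/|z|}$. Hence
\begin{equation}\label{eq.rad}
\sigma_k\big(H[g(|z|^2)]\big)=\binom nk(g')^{k-1}\Big(g'+\frac kn\tau g''\Big).
\end{equation}

We use the following standard facts \cite{Gar59,LT94,Blo05a}. The cone $\Gamma_k$ is convex and contains the positive semidefinite matrices, and its interior is $\{\sigma_1>0,\dots,\sigma_k>0\}$. The polarization of $\sigma_k$ is nonnegative on $\Gamma_k\times\dots\times\Gamma_k$. In particular
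\begin{equation}\label{eq.gar}
\tr\big(T_{k-1}(B)A\big)\ge0,\quad\sigma_k(A+B)\ge\sigma_k(A)+\sigma_k(B),\qquad\forall A,B\in\Gamma_k.
\end{equation}
Deleting an entry from a vector in $\Gamma_k$ gives a vector in $\Gamma_{k-1}$. Finally $|A|\le\tr A$ on $\Gamma_2$, so the entries of $Hu$ are measures dominated by $\Delta u$ when $u$ is $m$-subharmonic.

\begin{lemma}[cf.\ \cite{LT94}]\label{lem.ev}
Let $2\le k\le n-1$ and $a\in\Gamma_k$, $a_1\ge\dots\ge a_n$. Then:
\begin{enumerate}[\quad(i)]
\item $a_k\ge0$, and $|a_i|\le na_k$ for $i\ge k$;
\item $\sigma_j(a)\ge a_1\cdots a_j$ for $j<k$, and $|a_J|\le C\sigma_{k-1}(a)$ if $|J|=k-1$;
\item if $a_k>0$, then $\sigma_{k-1;i}(a)>0$ for every $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Deleting $a_1,\dots,a_{k-1}$ gives $a_k+\dots+a_n\ge0$, whence (i). For $j<k$ we have $\sigma_j=a_1\sigma_{j-1;1}+\sigma_{j;1}\ge a_1\sigma_{j-1;1}$. Iterating this and using (i) gives (ii). If $\sigma_{k-1;i}=0$, then $\sigma_{k;i}=\sigma_k\ge0$, so the vector obtained by deleting $a_i$ is still in $\Gamma_k$. If $a_k>0$, its $k-1$ largest entries are positive, which contradicts (ii).
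\end{proof}

\begin{lemma}[Dirichlet problem and comparison \cite{Li04,Blo05a}]\label{lem.dir}
Let $B$ be a ball and $f\in C^\infty(\overline B)$, $f>0$. There is an $m$-subharmonic $G\in C^\infty(\overline B)$ with $\sigma_m(HG)=f$ in $B$ and $G=0$ on $\partial B$. If $w\in C^2(\overline B)$ is $m$-subharmonic, $\sigma_m(Hw)\ge f$ in $B$ and $w\le0$ on $\partial B$, then $w\le G\le0$.
\end{lemma}

\begin{lemma}\label{lem.norm}
Let $u$ be $m$-subharmonic in $B_R$ with $\Delta u(B_R)\le1$, and let $R'<R$. There is a pluriharmonic $h$ in $B_{R'}$ such that $u-h\le0$ and $\|u-h\|_{L^1(B_{R'})}\le C$.
\end{lemma}

\begin{proof}
Write $u=U+w$, where $U\le0$ is the Newtonian potential of $\Delta u|_{B_R}$ and $w$ is harmonic. Then $\|U\|_{L^1(B_R)}\le C$. Fix $R''\in(R',R)$. The entries of $Hw=Hu-HU$ are harmonic and are bounded as distributions of order two, so $|Hw|\le C$ in $B_{R''}$.

Expand $w=\sum w_{a,b}$ in harmonic polynomials of bidegree $(a,b)$ in $(z,\bar z)$. These are orthogonal in $L^2(B_{R''})$, and $\sum z_j\bar z_lw_{j\bar l}=\sum ab\,w_{a,b}$. Thus the harmonic function $\tilde w:=\sum_{a,b\ge1}w_{a,b}$ is bounded in $L^2(B_{R''})$, and so $|\tilde w|\le C$ in $B_{R'}$. Take $h:=w-\tilde w+C$.
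\end{proof}

\section{Quantities and polynomials related to $m$-subharmonic functions}\label{sec.QP}

\subsection{The quantity $\theta$ and its properties}

For an $m$-subharmonic function $u$ define
\[
\theta(x,r):=\theta_u(x,r):=r^{\gamma+2-2n}\,\Delta u(B_r(x)).
\]
Since $m(\gamma+2)=2n$, the rescaled function $v(z):=r^\gamma u(x+rz)$ satisfies
\begin{equation}\label{eq.scale}
\theta_v(0,R)=\theta_u(x,rR),\qquad\int_E\sigma_m(Hv_\rho)=\int_{x+rE}\sigma_m(Hu_{r\rho}).
\end{equation}
The following monotonicity is well known (see, for example, \cite{HL18}).

\begin{lemma}\label{lem.mono}
If $u$ is $m$-subharmonic in $B_R(x)$, then $\theta(x,\cdot)$ is nondecreasing on $(0,R)$, and
\begin{equation}\label{eq.jensen}
M_su(x)-M_ru(x)=c_n\int_r^s\tau^{-\gamma-1}\theta(x,\tau)\,d\tau,\qquad0\le r<s<R.
\end{equation}
In particular, if $R\ge2$, then
\begin{equation}\label{eq.decay}
M_ru(x)\ge-Cr^{-\gamma}\|u\|_{L^1(B_2(x))},\qquad0<r\le1.
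\end{equation}
\end{lemma}

\begin{proof}
Identity \eqref{eq.jensen} is Jensen's formula. For the monotonicity we may assume, by mollification, that $u$ is smooth. The function $g(|z|^2):=M_{|z|}u(x)$ is an average of $u(x+\cdot)$ over the unitary group. So it is $m$-subharmonic, and $g'\ge0$. By \eqref{eq.rad}, $(\tau^{n/m}g')'\ge0$ wherever $g'>0$. Hence $\tau^{n/m}g'(\tau)=c\,\theta(x,\sqrt\tau)$ is nondecreasing. Finally, $\theta(x,1)$ and $-M_1u(x)$ are at most $C\|u\|_{L^1(B_2(x))}$, which gives \eqref{eq.decay}.
\end{proof}

We want to bound the Hessian mass from below by $\theta^m$. This fails for $\log|z_1|$, which has $\theta(0,r)=cr^\gamma$ and no mass. We will see that it holds as soon as $\theta$ grows more slowly. The reason is that $\Gamma_k$ is strictly convex away from the semidefinite matrices.

\begin{lemma}\label{lem.ray}
Let $2\le k\le n-1$, and let $A\in\Gamma_k$ have a negative eigenvalue. Then $\sigma_j(A)>0$ for $j<k$, and $T_{k-1}(A)>0$. Suppose moreover that a Hermitian matrix $T\ne0$ satisfies $\tr(TX)\ge0$ for all $X\in\Gamma_k$, and $\tr(TA)=0$. Then $T>0$, and
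\[
\{X\in\Gamma_k:\tr(TX)=0\}=\{tA:t\ge0\}.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem.ev}(i) the $k$-th largest eigenvalue of $A$ is positive. The first assertion then follows from parts (ii) and (iii) of that lemma. Thus, near $A$, the cone is given by $\sigma_k\ge0$, and $\sigma_k$ has nonzero gradient. The function $\tr(T\,\cdot)$ attains its minimum over $\Gamma_k$ at $A$. Hence $\sigma_k(A)=0$ and $T$ is a positive multiple of $T_{k-1}(A)$, so $T>0$.

The set $\mathcal F:=\{X\in\Gamma_k:\tr X=1,\ \tr(TX)=0\}$ is compact and convex. As $T>0$, every $X\in\mathcal F$ has a negative eigenvalue. By what we have just proved, $\sigma_j(X)>0$ for $j<k$ and $\sigma_k(X)=0$. If $\mathcal F$ contained two points, the polynomial $\sigma_k$ would vanish on the whole line through them. The intersection of that line with $\mathcal F$ would then be both open and closed in the line, contradicting compactness.
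\end{proof}

\begin{lemma}\label{lem.lower}
For each $\kappa\in(0,\gamma)$ there are a dyadic $R_0\ge2$ and $\delta>0$ with the following property. If $v$ is $m$-subharmonic in $B_{2R_0}$ and $\theta(0,R)\le R^{\gamma-\kappa}\theta(0,1)$ for all dyadic $R\in[1,2R_0]$, then
\[
\int_{B_{R_0}}\sigma_m(Hv_1)\ge\delta\,\theta(0,1)^m.
\]
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $v^j$ for $R_0=2^j$ and $\delta=1/j$, normalized by $\theta(0,1)=1$. They satisfy $\Delta v^j(B_R)\le R^{2n-2-\kappa}$ for dyadic $R\in[1,2^{j+1}]$. Along a subsequence, the measures $Hv^j$ converge weakly to a matrix valued measure $\mathcal H$ on $\C^n$. The fields $W:=\mathcal H*\psi$ and $V:=W*\psi$ are smooth, take values in $\Gamma_m$, and define closed $(1,1)$-forms. Moreover
\begin{equation}\label{eq.V}
\sigma_m(V)\equiv0,\qquad V\not\equiv0,\qquad\int_{B_R}\tr V\le CR^{2n-2-\kappa}\quad(R\ge1).
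\end{equation}

Let $U$ be the open set where $V$ has a negative eigenvalue. Let $x\in U$, $A:=V(x)$ and $T:=T_{m-1}(A)$. By \eqref{eq.gar} we have $\tr(TW)\ge0$, while the $\psi$-average of this function about $x$ is $\tr(TA)=m\sigma_m(A)=0$. By Lemma \ref{lem.ray}, $W$ is a nonnegative multiple of $V(x)$ at each point of $B_{1/2}(x)$.

Choose $y\in B_{1/2}(x)$ with $W(y)\ne0$. The same conclusion at points $x'$ near $x$ shows that $V(x')$ is a multiple of $W(y)$. Hence $V=fA$ near $x$, for a smooth real function $f$. In coordinates where $A=\diag a$, closedness gives $a_j\partial_lf=0$ for $l\ne j$. At least two of the $a_j$ are nonzero, so $f$ is constant near $x$. Thus $V$ is constant on each component of $U$, and therefore each component is closed.

If $U\neq\emptyset$, it follows that $V$ is a nonzero constant. If $U=\emptyset$, then $V$ is the complex Hessian of a plurisubharmonic function, and $R^{2-2n}\int_{B_R}\tr V$ is nondecreasing by Lelong's theorem. Both cases contradict \eqref{eq.V}.
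\end{proof}

\subsection{Polynomials $L_k,L_k^e$ and their properties}

For $2\le k\le n-1$, Hermitian matrices $A,B$ and a unit vector $e$, set
\[
L_k(B;A):=\frac d{dt}\Big|_{t=0}\sigma_k(B+tA),\qquad L_k^e(B;A):=\frac d{dt}\Big|_{t=0}\sigma_k(B^e+tA^e).
\]

\begin{lemma}\label{lem.L}
\begin{enumerate}[(i)]
\item If $B=\diag b$, then $L_k$ and $L_k^e$ are linear combinations, with coefficients bounded by $C(n)$, of the products $A_{jl}\,b_J$ with $|J|=k-1$ and $j,l\notin J$. Consequently
\[
|L_k(B;A)|+|L_k^e(B;A)|\le C|A|\,\sigma_{k-1}(B),\qquad\forall B\in\Gamma_k.
\]
\item If $u,v,\eta$ are smooth and $\eta$ has compact support, then
\[
\int\eta\,L_k(Hv;Hu)=\int u\,L_k(Hv;H\eta),
\]
and the same holds for $L_k^e$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the Cauchy--Binet formula, $\sigma_k(X)$ and $\sigma_k(X^e)$ are bounded linear combinations of the $k\times k$ minors of $X$. Differentiating the minors at a diagonal matrix gives the first part of (i), and Lemma \ref{lem.ev}(ii) gives the second.

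The volume form $L_k(Hv;Hu)\,dx$ is a constant multiple of $dd^cu\wedge(dd^cv)^{k-1}\wedge(dd^c|z|^2)^{n-k}$, so (ii) for $L_k$ is Stokes' theorem. For $L_k^e$, apply this on each complex hyperplane parallel to $e^\perp$.
\end{proof}

Taking $u=v$, we get for smooth $k$-subharmonic $v$ the inequality of Chern--Levine--Nirenberg type
\begin{equation}\label{eq.cln}
\int\eta\,\sigma_k(Hv)\le C\int|v|\,|H\eta|\,\sigma_{k-1}(Hv),
\end{equation}
which is also true for $k=1$.

The next lemma says that, after multiplication by $\sigma_{k-1}(B)$, a matrix $A\in\Gamma_k$ is almost positive semidefinite modulo $L_k$ and $L_k^e$.

\begin{lemma}\label{lem.key}
There is $K=K(n,k)\ge1$ such that
\begin{equation}\label{eq.key}
\sigma_{k-1}(B)\big(A(e)+\ve\tr A\big)+\frac1kL_k^e(B;A)+K\ve^{-K}L_k(B;A)\ge0
\end{equation}
for all $A,B\in\Gamma_k$, all unit vectors $e$ and all $\ve\in(0,1]$.
\end{lemma}

The proof is given in Section \ref{sec.app}. As a consequence, when integrated against $\sigma_{k-1}(Hv)$, a $k$-subharmonic function has only logarithmic singularities.

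\begin{lemma}\label{lem.log}
Let $2\le k\le n-1$, $0<R'<R\le R'+1$ and $s_0:=(R-R')/4$. If $u,v$ are smooth and $k$-subharmonic in $B_R$ and $u\le0$, then for $0<s\le s_0$
\[
\int_{B_{R'}}(-M_su)\,\sigma_{k-1}(Hv)\le C\log\frac2s\ \|u\|_{L^1(B_R)}\int_{B_R}\sigma_{k-1}(Hv).
\]
\end{lemma}

\begin{proof}
Put $d\mu:=\sigma_{k-1}(Hv)\,dx$. We may assume that $\|u\|_{L^1(B_R)}\le1$ and $\mu(B_R)\le1$. For $R'\le\varrho\le(R+R')/2$ and $0<s\le2s_0$ set
\[
J_\varrho(s):=\int_{B_\varrho}(-M_su)\,d\mu.
\]
The mean of $u$ over a sphere is at least its mean over the ball, so $J_\varrho(s)\le Cs^{-2n}$.

\emph{Step 1.} Let $\varrho'<\varrho$, and let $0\le\eta\in C_c^\infty(B_\varrho)$ equal $1$ on $B_{\varrho'}$. Define
\[
F(h):=\int\eta(x)u(x+h)\,d\mu(x),\qquad f(s):=M_sF(0)=\int\eta\,M_su\,d\mu.
\]
Then $f\le0$, $f'\ge0$ and $J_{\varrho'}\le-f$. Fix $h$ and $e$. Apply \eqref{eq.key} with $A=Hu(x+h)$ and $B=Hv(x)$, multiply by $\eta(x)$ and integrate. By Lemma \ref{lem.L},
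\[
HF(h)(e)+\ve\tr HF(h)\ge-C\ve^{-K}\int_{B_\varrho}|u(x+h)|\,d\mu(x).
\]
Now take $h=se$ and average over $e$. The mean of $4\tr HF$ is $f''+(2n-1)f'/s$. The number $4HF(se)(e)$ is the Laplacian at $\zeta=s$ of the function $\zeta\mapsto F(\zeta e)$ on $\C$, so its mean is $f''+f'/s$. Therefore $y:=sf'\ge0$ satisfies
\[
y'\ge-2n\ve\,\frac ys-Cs\,\ve^{-K}J_\varrho(s).
\]
At each $s$ we choose $\ve=s^{1/K}$. This gives
\begin{equation}\label{eq.ode}
\big(y\,e^{2nKs^{1/K}}\big)'\ge-CJ_\varrho(s).
\end{equation}

\emph{Step 2.} Since $-C\le f\le0$ on $[s_0,2s_0]$, there is $s_1$ in this interval with $y(s_1)\le C$. Integrating \eqref{eq.ode} from $s$ to $s_1$, we obtain for $s\le s_0$
\[
y(s)\le C+C\int_s^{2s_0}J_\varrho(\tau)\,d\tau,\qquad J_{\varrho'}(s)\le C+\int_s^{s_0}\frac{y(\tau)}\tau\,d\tau.
\]
Hence a bound $J_\varrho\le Cs^{-\nu}$ implies $J_{\varrho'}\le Cs^{1-\nu}$ if $\nu>1$, and $J_{\varrho'}\le C\log(2/s)$ if $\nu=1/2$. Start from $\nu=2n+1/2$ and $\varrho=(R+R')/2$, and shrink the radius to $R'$ in $2n+1$ steps.
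\end{proof}

\begin{corollary}\label{cor.mass}
If $u$ is $m$-subharmonic in $B_4$ and $\Delta u(B_4)\le1$, then
\[
\int_{B_2}\sigma_m(Hu_r)\le C\Big(\log\frac2r\Big)^{m-1},\qquad0<r\le1.
\]
\end{corollary}

\begin{proof}
As $|Hu_r|\le Cr^{-2n}$ in $B_2$, we may assume that $r$ is small. By Lemma \ref{lem.norm} we may also assume that $u\le0$ in $B_3$ and $\|u\|_{L^1(B_3)}\le C$. With the smooth function $w:=u*\psi_r$ we have $u_r=\int\psi_r(h)M_{|h|}w\,dh$. So Lemma \ref{lem.log} yields
\begin{equation}\label{eq.ur}
\int_{B_{R'}}(-u_r)\,\sigma_{k-1}(Hu_r)\le C\log\frac2r\int_{B_R}\sigma_{k-1}(Hu_r)
\end{equation}
for $2\le k\le m$ and fixed $2\le R'<R\le5/2$. Apply \eqref{eq.cln} and \eqref{eq.ur} for $k=m,m-1,\dots,2$, on increasing balls. The last integral is at most $\int_{B_{5/2}}\sigma_1(Hu_r)\le1$.
\end{proof}

\section{Proof of the main theorems}\label{sec.proof}

\subsection{Construction of the barriers}

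The first barrier is the smoothed fundamental solution
\[
\Phi_\rho(z):=-(\rho^2+|z|^2)^{-\gamma/2}.
\]
By \eqref{eq.rad} it is $m$-subharmonic, and
\begin{equation}\label{eq.Phi}
\sigma_m(H\Phi_\rho)=c\,\rho^2(\rho^2+|z|^2)^{-n-1}.
\end{equation}
The second barrier decays faster. Set
\[
\alpha:=\frac\gamma{2m-1},\qquad\gamma':=\gamma+\alpha=\frac{2(n-m)}{m-1/2},\qquad\Psi(z):=-|z|^{-\gamma'}.
\]
The function $\Psi$ is not $m$-subharmonic, but it is a subsolution in the weaker sense of Sz\'ekelyhidi \cite{Sze18}.

\begin{lemma}\label{lem.Psi}
There are $\ve_0\in(0,(2/3)^{\gamma'})$ and $C$ such that, for $1/2\le|z|\le3/2$ and every Hermitian $P\ge0$,
\[
|P|\le C+C\,\big|\sigma_m\big(H\Psi(z)-\ve_0I+P\big)\big|.
\]
\end{lemma}

\begin{proof}
The eigenvalue vector of $H\Psi$ is a positive multiple of $a=(1,\dots,1,-\gamma'/2)$. We have $\sigma_{k-1;n}(a)>0$. For $i<n$ and $2\le k\le m$,
\[
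\sigma_{k-1;i}(a)=\binom{n-2}{k-2}\Big(\frac{n-k}{k-1}-\frac{\gamma'}2\Big)>0.
\]
So, for small $\ve_0$, the matrix $X:=H\Psi(z)-\ve_0I$ satisfies $T_{k-1}(X)\ge cI$ for $1\le k\le m$. By Lemma \ref{lem.r1}, $\sigma_k(X+tP_e)\ge ct-C$ for these $k$, all $t\ge0$ and all directions $e$. Let $t$ be the largest eigenvalue of $P$, so that $P\ge tP_e$ for some $e$. If $ct\ge C$, then $X+tP_e\in\Gamma_m$, and \eqref{eq.gar} gives $\sigma_m(X+P)\ge ct-C$.
\end{proof}

With these barriers we show that no logarithm is lost on a small cluster of balls, however the balls are arranged inside the cluster.

\begin{lemma}\label{lem.cluster}
Let $v$ be $m$-subharmonic in $B_4$. Let $E=\bigcup_{i=1}^NB_\rho(y_i)$ be contained in $B_s$, where $s\le1/16$ and $Ns^\alpha\le1$. Then
\[
\int_E\sigma_m(Hv_\rho)\le C\big(\Delta v(B_4)\big)^m,\qquad C=C(n,m).
\]
\end{lemma}

\begin{proof}
\emph{Step 1.} We may assume that $\Delta v(B_4)\le1$ and, by Lemma \ref{lem.norm}, that $v\le0$ in $B_{7/2}$ and $\|v\|_{L^1(B_{7/2})}\le C$. Lemma \ref{lem.mono} gives $|Hv_\rho|\le C\rho^{-\gamma-2}$, and hence $\sigma_m(Hv_\rho)\le C\rho^{-2n}$, in $B_1$.

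Let $0\le\eta\le1$ be smooth, equal to $1$ on $E$ and supported in $\bigcup B_{2\rho}(y_i)\subset B_{2s}$. By Lemma \ref{lem.dir} we can solve
\[
\sigma_m(HG)=\eta\,\sigma_m(Hv_\rho)+\sigma_m(I)\ \text{ in }B_3,\qquad G=0\ \text{ on }\partial B_3.
\]
In view of \eqref{eq.gar} and \eqref{eq.Phi}, comparison gives
\[
G\ge v_\rho+|z|^2-9\qquad\text{and}\qquad G\ge C\sum_{i=1}^N\Phi_\rho(z-y_i)+|z|^2-9.
\]
The second inequality shows that
\begin{equation}\label{eq.G1}
-G(z)\le CN|z|^{-\gamma},\qquad2s\le|z|\le3.
\end{equation}
The first shows that $\|G\|_{L^1(B_3)}\le C$. Together with \eqref{eq.decay}, this gives
\begin{equation}\label{eq.G2}
\int_{B_{2d}\cap B_3}(-G)\le Cd^{2n-\gamma},\qquad0<d\le3.
\end{equation}

\emph{Step 2.} Let $\Lambda$ be the maximum of $G/\Psi$ over $\{2s\le|z|\le3\}$. We claim that $\Lambda\le C$. We may assume $\Lambda\ge1$. Let the maximum be attained at $z_0$, and put $d:=|z_0|<3$. If $d\le4s$, then \eqref{eq.G1} gives $\Lambda\le CNd^\alpha\le C$.

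Suppose $d>4s$. We use the Alexandrov--Bakelman--Pucci argument, as in \cite{Blo05b,Sze18}. Put $\hat z:=z_0/d$ and $D:=\overline{B_{1/2}(\hat z)}\cap\overline{B_{3/d}}$, and define on $D$
\[
\tilde G(z):=\Lambda^{-1}d^{\gamma'}G(dz),\qquad w:=\tilde G-\Psi+\ve_0|z-\hat z|^2.
\]
Since $dD$ lies outside $B_{2s}$, we have $\tilde G\ge\Psi$ and $0\le\sigma_m(H\tilde G)\le C$ on $D$. Also $w(\hat z)=0$, and $w\ge\ve_0/4$ on $\partial D$. On the part of $\partial D$ in $\partial B_{3/d}$, this last inequality holds because $\tilde G=0$ and $-\Psi\ge(2/3)^{\gamma'}$.

For every $\xi\in\R^{2n}$ with $|\xi|<\ve_0/4$, the function $w-\xi\cdot(z-\hat z)$ therefore attains its minimum over $D$ at an interior point. That point belongs to
\[
Z:=\{z\in\operatorname{int}D:\ D^2w\ge0,\ w\le\ve_0/8\},
\]
where $D^2w$ is the real Hessian. By the area formula, $\int_Z\det D^2w\ge c$. On $Z$ we have $Hw\ge0$ and $H\tilde G=H\Psi-\ve_0I+Hw$, so Lemma \ref{lem.Psi} gives $\Delta w=4\tr Hw\le C$. Thus $\det D^2w\le C$ on $Z$, and $|Z|\ge c$.

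On $Z$ we also have $\tilde G\le\Psi+\ve_0/8\le-c$. Scaling back and using \eqref{eq.G2}, we find $c\Lambda d^{2n-\gamma'}\le Cd^{2n-\gamma}$. Hence $\Lambda\le Cd^\alpha\le C$, as claimed.

\emph{Step 3.} By Step 2, $|G|\le C$ in the shell $\{1<|z|<2\}$. Apply \eqref{eq.cln} to $G$, first with $k=m$ and a cutoff which equals $1$ on $B_{3/2}$ and is supported in $B_2$. Then apply it with $k=m-1,\dots,1$ and cutoffs supported in the shell. This gives $\int_{B_1}\sigma_m(HG)\le C$. Since $\sigma_m(Hv_\rho)\le\sigma_m(HG)$ on $E$, the lemma follows.
\end{proof}

\subsection{Lemma \ref{lem.pack} implies Theorems \ref{thm.main}--\ref{thm.herm}}

Set
\[
q_0:=\frac{2n-2}\gamma=\frac{m(n-1)}{n-m},\qquad\text{so that}\quad m<q_0<p.
\]

\begin{lemma}\label{lem.pack}
Let $q>q_0$, and let $u$ be $m$-subharmonic in $B_8$ with $\Delta u(B_8)\le1$. Then for every $0<r\le1$ and every $r$-separated set $X\subset B_1$,
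\[
\sum_{x\in X}\theta(x,r)^q\le C(n,m,q).
\]
\end{lemma}

The example $\log|z_1|$ shows that the lemma is false for $q<q_0$.

\begin{proof}[\textbf{Proof of Theorem \ref{thm.main}}]
By covering and scaling we may assume that $\Omega=B_9$, $\Omega'=B_1$ and $\|u\|_{L^1(B_9)}\le1$. Then $\Delta u(B_8)\le C$, and $u\le C$ in $B_1$. So it suffices to estimate $|\{u<-t\}\cap B_1|$ for large $t$.

Fix $q\in(q_0,p)$. Averaging Lemma \ref{lem.pack} over the translates of the lattice $\tau\mathbb Z^{2n}$ gives $\|\theta(\cdot,\tau)\|_{L^q(B_1)}\le C\tau^{2n/q}$ for $\tau\le1$. Since $2n/q>\gamma$, formula \eqref{eq.jensen} and Minkowski's inequality yield
\[
\|M_ru-u\|_{L^q(B_1)}\le C\int_0^r\tau^{2n/q-\gamma-1}\,d\tau\le Cr^{2n/q-\gamma},\qquad0<r\le1.
\]
By \eqref{eq.decay}, $M_ru\ge-C_0r^{-\gamma}$ in $B_1$. Choose $r$ so that $t=2C_0r^{-\gamma}$. Then
\[
|\{u<-t\}\cap B_1|\le|\{M_ru-u>t/2\}\cap B_1|\le Ct^{-q}r^{2n-q\gamma}\le Cr^{2n}\le Ct^{-p}.\qedhere
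\]
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm.grad}}]
We may assume that $u\le0$ in $B_9$ and $\|u\|_{L^1(B_9)}\le1$. Let $0\le\eta\in C_c^\infty(B_2)$ equal $1$ on $B_1$. By \eqref{eq.ur} with $k=2$, and by Theorem \ref{thm.main} (note that $p>2$), we have for small $r$
\[
\int\eta|\nabla u_r|^2=\int\eta(-u_r)\Delta u_r+\frac12\int u_r^2\,\Delta\eta\le C\log\frac2r.
\]
The Riesz decomposition of $u$ gives $\|\nabla u-\nabla u_r\|_{L^1(B_1)}\le Cr^{1/2}$. Taking $r=t^{-2}$, we obtain $|\{|\nabla u|>t\}\cap B_1|\le Ct^{-2}\log t$ for large $t$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm.herm}}]
This is a standard perturbation argument. For $\ve>0$ let $\mathcal S_\ve$ be the class of $C^2$ functions $v\le0$ with $\tr Hv\ge0$ and $Hv+\ve(\tr Hv)I\in\Gamma_m$. Fix $q'\in(q,p)$.

\emph{Step 1.} There is $C_1$ with the following property. For each $T\ge1$ there is $\ve>0$ such that every $v\in\mathcal S_\ve$ defined in $B_{10}$ with $v_1(0)=-1$ satisfies
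\begin{equation}\label{eq.pert}
|\{v<-2T\}\cap B_5|\le C_1T^{-p}.
\end{equation}
Indeed, the subharmonic functions $v\le0$ in $B_{10}$ with $v_1(0)=-1$ form a compact subset of $L^1_{\rm loc}$ \cite[Theorem 4.1.9]{Hor}. The class $\mathcal S_\ve$ is preserved by mollification, so any limit of such functions as $\ve\to0$ is $m$-subharmonic. By Theorem \ref{thm.main} the limit satisfies $|\{v<-T\}\cap B_5|\le CT^{-p}$. Convergence in measure now gives \eqref{eq.pert}, with $C_1=2C$, for small $\ve$.

\emph{Step 2.} Let $u\in\mathcal S_\ve$ be defined in $B_2$, with $\|u\|_{L^1(B_2)}\le1$. Let $\varrho\le1$ and $t\ge t_0$, with $t_0$ large. For each $x\in B_\varrho$ with $u(x)<-2Tt$ there is, by continuity, $r<1/10$ with $u_r(x)=-t$. Necessarily $r\le Ct^{-1/(2n)}$. The sub-mean value inequality on balls of radius $2r$ gives $u<-c_0t$ in $B_r(x)$, with $c_0=c_0(n)<1$.

By Vitali's lemma, choose disjoint balls among these whose fivefold dilates cover all such $x$. Applying \eqref{eq.pert} to $u(x+r\,\cdot)/t$ for each chosen ball, we get
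\[
|\{u<-2Tt\}\cap B_\varrho|\le C_2T^{-p}\,\big|\{u<-c_0t\}\cap B_{\varrho+Ct^{-1/(2n)}}\big|,
\]
where $C_2$ does not depend on $T$. Fix $T$, and with it $\ve$, so that $C_2T^{-p}\le(2T/c_0)^{-q'}$. Iterate along $t_j=(2T/c_0)^jt_0$. The increments of the radius sum to less than $1/2$ if $t_0$ is large. Hence $|\{u<-t\}\cap B_{1/2}|\le Ct^{-q'}$, and so $\|u\|_{L^q(B_{1/2})}\le C$.

\emph{Step 3.} Normalize $\sup_X\varphi=0$. About each point of $X$ choose a chart $B_3$ in which a constant multiple of $\omega$ is close to the Euclidean metric. Since $|A|\le\tr A$ on $\Gamma_m$, we can do this so that every form $A$ in the G\aa rding cone of $\omega$ satisfies $\tr A\ge0$ and $A+\ve(\tr A)I\in\Gamma_m$. Then $\varphi+C(|z|^2-9)\in\mathcal S_\ve$ in $B_2$, with $C$ depending on $\chi$ and the chart. The sub-mean value inequality along chains of overlapping balls gives $\|\varphi\|_{L^1(X)}\le C$. Finitely many of the balls $B_{1/2}$ cover $X$, so Step 2 finishes the proof.
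\end{proof}

\subsection{Proof of Lemma \ref{lem.pack}}

\begin{proof}[\textbf{Proof of Lemma \ref{lem.pack}}]
An $r$-separated set is a union of at most $C(n)$ sets that are $4r$-separated. Since $\theta$ is monotone, it is therefore enough to consider dyadic $r$. Note that $\theta(x,r)\le1$ for $x\in B_1$ and $r\le2$.

Fix $q_1\in(q_0,q)$, and then $\kappa\in(0,\gamma)$ so small that
\[
\beta:=(q_1-1)(\gamma-\kappa)-(2n-2-\gamma)>0.
\]
Let $R_0$ and $\delta$ be given by Lemma \ref{lem.lower}, and put $\rho_0:=1/(2R_0)$. For dyadic $\rho\le\rho_0$, call $y\in B_1$ \emph{$\rho$-charged} if
\[
\int_{B_{R_0\rho}(y)}\sigma_m(Hu_\rho)\ge\delta\,\theta(y,\rho)^m.
\]
Let $S_\ell(r)$ be the supremum of $\sum_{x\in X}\theta(x,r)^\ell$ over all $r$-separated $X\subset B_1$. Let $S_\ell^*(r)$ be the same supremum taken over sets of $r$-charged points, with the convention $S_\ell^*(r):=1$ for $r>\rho_0$. Balls of radius $R_0\rho$ with $\rho$-separated centers have bounded overlap. So Corollary \ref{cor.mass} gives
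\begin{equation}\label{eq.Sstar}
S_\ell^*(\rho)\le S_m^*(\rho)\le C\Big(\log\frac2\rho\Big)^{m-1},\qquad\ell\ge m.
\end{equation}

\emph{Step 1.} We show that for $\ell\in\{q_1,q\}$,
\begin{equation}\label{eq.red}
S_\ell(r)\le C\sum_{\rho\in[r,1]\text{ dyadic}}\Big(\frac r\rho\Big)^\beta S_\ell^*(\rho).
\end{equation}
Let $X\subset B_1$ be $r$-separated. For $x\in X$ choose a dyadic $\rho(x)\in[r,1]$ that maximizes $\rho^{\kappa-\gamma}\theta(x,\rho)$. If $\rho(x)\le\rho_0$, then $x$ is $\rho(x)$-charged, by Lemma \ref{lem.lower} and \eqref{eq.scale}.

Fix $\rho$ and let $X_\rho:=\{x\in X:\rho(x)=\rho\}$. Go through $X_\rho$ in decreasing order of $\theta(x,\rho)$, keeping a point if its distance from all points already kept is at least $\rho$. This produces a $\rho$-separated set $Y\subset X_\rho$. Each $x\in X_\rho$ can be assigned to some $y\in Y$ with $|x-y|<\rho$ and $\theta(x,\rho)\le\theta(y,\rho)$. The points assigned to $y$ satisfy
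\[
\theta(x,r)\le\Big(\frac r\rho\Big)^{\gamma-\kappa}\theta(y,\rho),\qquad\sum_x\theta(x,r)\le C\Big(\frac\rho r\Big)^{2n-2-\gamma}\theta(y,2\rho).
\]
The first inequality comes from the choice of $\rho(x)$. The second holds because the balls $B_r(x)\subset B_{2\rho}(y)$ have bounded overlap. Therefore
\[
\sum_{x\in X_\rho}\theta(x,r)^\ell\le C\Big(\frac r\rho\Big)^\beta\sum_{y\in Y}\theta(y,2\rho)^\ell.
\]
If $\rho\le\rho_0$, then $\theta(y,2\rho)\le2^\gamma\theta(y,\rho)$ by the choice of $\rho(y)$, and the last sum is at most $CS_\ell^*(\rho)$. If $\rho>\rho_0$, it is at most $\#Y\le C$. This proves \eqref{eq.red}. Combined with \eqref{eq.Sstar}, it gives
\begin{equation}\label{eq.Slog}
S_{q_1}(r)\le C\Big(\log\frac2r\Big)^{m-1}.
\end{equation}

\emph{Step 2.} Let $\rho\le\rho_0$ and $0<\lambda\le1$. Let $Y$ be a $\rho$-separated set of $N\ge1$ points, each $\rho$-charged and with $\theta(y,\rho)\ge\lambda$. We claim that for every integer $k\ge1$,
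\begin{equation}\label{eq.N}
N^{1-1/k}\lambda^{q_1}\le C_k(\log2N)^{m-1},
\end{equation}
where $C_k$ is independent of $\rho$.

A ball of radius $R_0\rho$ can be covered by $N_0=N_0(n,R_0)$ balls of radius $\rho$ centered in it. Put $R_1:=\sqrt{2n}+R_0+1$, and let $\tau$ be the largest dyadic number with
\[
R_1\tau\le\frac1{16},\qquad N_0N(R_1\tau)^\alpha\le1.
\]
Then $\log(1/\tau)\le C\log2N$. If $\rho>\tau^{k+1}$, then \eqref{eq.N} follows from \eqref{eq.Sstar}. So assume that $\rho\le\tau^{k+1}$.

We look for a scale at which a large part of $Y$ is grouped into small clusters. Let $\mathcal Q_j$ be the family of half-open dyadic cubes of side $\tau^j$ that meet $Y$. Put $N_Q:=\#(Y\cap Q)$, and consider the entropies
\[
h_j:=\sum_{Q\in\mathcal Q_j}\frac{N_Q}N\log\frac N{N_Q}\in[0,\log N].
\]
There is $j\in\{1,\dots,k\}$ with $h_{j+1}-h_j\le k^{-1}\log N$. For each $Q\in\mathcal Q_j$, let $Q^*\in\mathcal Q_{j+1}$ be a subcube of $Q$ containing the most points of $Y$. By Jensen's inequality,
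\[
h_{j+1}-h_j\ge\sum_{Q\in\mathcal Q_j}\frac{N_Q}N\log\frac{N_Q}{N_{Q^*}}\ge-\log\sum_{Q\in\mathcal Q_j}\frac{N_{Q^*}}N.
\]
Thus
\begin{equation}\label{eq.ent}
\sum_{Q\in\mathcal Q_j}N_{Q^*}\ge N^{1-1/k}.
\end{equation}

Put $r:=\tau^j$, and choose a point $y_Q\in Y\cap Q^*$ for each $Q\in\mathcal Q_j$. Since $\rho\le\tau r$, the union of the balls $B_{R_0\rho}(y)$, $y\in Y\cap Q^*$, is covered by at most $N_0N$ balls of radius $\rho$ contained in $B_{R_1\tau r}(y_Q)$. Apply Lemma \ref{lem.cluster} to $v(z):=r^\gamma u(y_Q+rz)$, with $s=R_1\tau$ and with $\rho/r$ in place of $\rho$. By \eqref{eq.scale} and bounded overlap,
\[
N_{Q^*}\lambda^m\le C\,\theta(y_Q,4r)^m.
\]
As $q_1\ge m$, this implies $N_{Q^*}\lambda^{q_1}\le C\theta(y_Q,4r)^{q_1}$. The points $y_Q$ lie in distinct cubes of side $r$, so they split into at most $C(n)$ sets that are $4r$-separated. Hence \eqref{eq.ent} and \eqref{eq.Slog} give
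\[
N^{1-1/k}\lambda^{q_1}\le CS_{q_1}(4r)\le C\Big(k\log\frac1\tau\Big)^{m-1},
\]
which proves \eqref{eq.N}.

\emph{Step 3.} Fix $q_2\in(q_1,q)$. For $k$ large enough, \eqref{eq.N} implies $N\le C\lambda^{-q_2}$. Sort a $\rho$-separated set of $\rho$-charged points according to the dyadic number $\lambda$ with $\lambda\le\theta(y,\rho)<2\lambda$. We obtain
\[
S_q^*(\rho)\le C\sum_{\lambda\le1\text{ dyadic}}\lambda^{q-q_2}\le C,
\]
uniformly in $\rho$. Now \eqref{eq.red} with $\ell=q$ gives $S_q(r)\le C$.
\end{proof}

\section{Appendix: proof of Lemma \ref{lem.key}}\label{sec.app}

\begin{proof}[\textbf{Proof of Lemma \ref{lem.key}}]
\emph{Step 1.} By \eqref{eq.gar}, $L_k(B;A)\ge0$ for $A,B\in\Gamma_k$. It suffices to prove \eqref{eq.key} for each fixed $\ve$ with some finite constant $C(\ve)\ge0$ in place of $K\ve^{-K}$. Indeed, the least such constant is a nonincreasing function of $\ve$, and it is semialgebraic by the Tarski--Seidenberg theorem. A semialgebraic function of $1/\ve$ grows at most polynomially \cite[Proposition 2.6.1]{BCR98}.

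Suppose then that for some $\ve>0$ there are $A_j,B_j\in\Gamma_k$ and unit vectors $e_j$ with
\begin{equation}\label{eq.contra}
\sigma_{k-1}(B_j)\big(A_j(e_j)+\ve\tr A_j\big)+\frac1kL_k^{e_j}(B_j;A_j)+jL_k(B_j;A_j)<0.
\end{equation}
After adding a small multiple of $I$, we may assume that $B_j$ is in the interior of $\Gamma_k$. By homogeneity and unitary invariance we may also assume that
\[
\tr A_j=1,\qquad B_j=\diag b^j,\qquad b_1^j\ge\dots\ge b_n^j,\qquad b_k^j=1.
\]
Then $|b_i^j|\le n$ for $i\ge k$, by Lemma \ref{lem.ev}(i). Pass to a subsequence such that $A_j\to A$, $e_j\to e$ and, for some $l\in\{0,\dots,k-1\}$,
\[
b_1^j,\dots,b_l^j\to+\infty,\qquad(b_{l+1}^j,\dots,b_n^j)\to b=(b_{l+1},\dots,b_n).
\]
The vector $b$ lies in $\Gamma_{k-l}\subset\R^{n-l}$, and its $(k-l)$-th largest entry is $1$.

\emph{Step 2.} Put $\pi_j:=b_1^j\cdots b_l^j$. For $|J|=k-1$ the quotient $b_J^j/\pi_j$ is bounded, and it tends to zero unless $J\supset\{1,\dots,l\}$. Therefore
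\[
\frac{\sigma_{k-1}(b^j)}{\pi_j}\to\sigma_{k-1-l}(b)>0,\qquad
\frac{\sigma_{k-1;i}(b^j)}{\pi_j}\to
\begin{cases}0,&i\le l,\\ \sigma_{k-1-l;i}(b)>0,&i>l.\end{cases}
\]
The positivity follows from Lemma \ref{lem.ev} if $k-l\ge2$, and is trivial if $k-l=1$. Thus $T_{k-1}(B_j)/\pi_j$ converges to a diagonal matrix $T$ whose first $l$ diagonal entries vanish and whose other diagonal entries are positive. By \eqref{eq.gar}, $\tr(TX)\ge0$ for all $X\in\Gamma_k$.

Divide \eqref{eq.contra} by $\pi_j$. The first two terms stay bounded, by Lemma \ref{lem.L}(i). Hence $\tr(TA)=0$, and
\begin{equation}\label{eq.lim}
\sigma_{k-1-l}(b)\big(A(e)+\ve\big)+\limsup_{j\to\infty}\frac{L_k^{e_j}(B_j;A_j)}{k\,\pi_j}\le0.
\end{equation}

\emph{Step 3.} Suppose that $A\ge0$. Then $\tr(TA)=0$ forces $A_{ii}=0$ for $i>l$, and so $A_{ii'}=0$ for $i,i'>l$. By Lemma \ref{lem.L}(i), $L_k^{e_j}(B_j;A_j)/\pi_j$ is a bounded combination of the terms $(A_j)_{ii'}\,b_J^j/\pi_j$ with $i,i'\notin J$. If $J\supset\{1,\dots,l\}$, then $i,i'>l$ and the first factor tends to zero. Otherwise the second factor does. So the upper limit in \eqref{eq.lim} is zero, and $A(e)\le-\ve$. This is a contradiction.

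\emph{Step 4.} Suppose that $A$ has a negative eigenvalue. Lemma \ref{lem.ray} gives $T>0$. Hence $l=0$, $B_j\to B:=\diag b$ and $T=T_{k-1}(B)$.

If $\sigma_k(B)>0$, then $B$ is an interior point of $\Gamma_k$ by Lemma \ref{lem.ev}(ii), so $B-tI\in\Gamma_k$ for some $t>0$. The nonnegativity of the polarization of $\sigma_k$ then gives $\tr(TA)=L_k(B;A)\ge L_k(tI;A)>0$, which is false. Therefore $\tr(TB)=k\sigma_k(B)=0$, and Lemma \ref{lem.ray} shows that $B$ is a positive multiple of $A$. Now \eqref{eq.lim} becomes
\begin{equation}\label{eq.last}
\sigma_{k-1}(A)A(e)+\sigma_k(A^e)\le-\ve\,\sigma_{k-1}(A)<0.
\end{equation}
On the other hand, write $A=\diag a$. By Lemma \ref{lem.r1} and the identity $\sigma_j=\sigma_{j;i}+a_i\sigma_{j-1;i}$,
\begin{align*}
\sigma_{k-1}(A)A(e)+\sigma_k(A^e)&=\sum_{i=1}^n\big(a_i\sigma_{k-1}(a)+\sigma_{k;i}(a)\big)|e_i|^2\\
&=\sigma_k(a)+\sum_{i=1}^n\sigma_{k-2;i}(a)\,a_i^2|e_i|^2\ge0,
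\end{align*}
where $e_i$ now denote the coordinates of $e$. This contradicts \eqref{eq.last}.
\end{proof}

\end{document}
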